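\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype,amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em,itemsep=3pt}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Comp}{\mathcal C}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

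\title[A $\Lambda(1)$ set need not be $\Lambda(2)$]{A $\Lambda(1)$ set need not be $\Lambda(2)$ and a reflexive translation-invariant subspace of $L^1$ need not be Hilbertian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A set of integers is a $\Lambda(p)$ set if the $L^p$ and $L^{p/2}$ quasi-norms are equivalent on the trigonometric polynomials with spectrum in that set.
We prove that for every $0<q\leq2$ there is a $\Lambda(5q/8)$ set that is not a $\Lambda(q)$ set. In particular $\Lambda(1)$ does not imply $\Lambda(2)$, which answers a question going back to Rudin \cite{Rud60}.
We deduce that $L^1(\T)$ has a reflexive translation-invariant subspace that is not isomorphic to a Hilbert space.
\end{abstract}
\maketitle

\section*{Introduction and main results}

The closed span of the Rademacher functions is the model of a reflexive translation-invariant subspace of $L^1$.
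Nasseri \cite{Nas26} recently proved that the quotient by this subspace embeds into $L^1$, settling a question from \cite{GM97} about the position of reflexive subspaces.
A more basic question is which reflexive spaces can occupy a translation-invariant position at all.
Without invariance, stable random variables give copies of $\ell_s$ for every $1<s\leq2$.
With invariance, the only infinite-dimensional examples known have been isomorphic to Hilbert spaces.
Whether there are others is a form of Rudin's $\Lambda(p)$ problem in the range $p\leq2$.
We construct such a subspace.

Scalars are complex, $\T$ is the unit circle, and every torus carries its Haar probability measure.
For $m\in\Z^d$ and $z\in\T^d$ write
\[
 z^m\coloneqq z_1^{m_1}\cdots z_d^{m_d},\qquad
 |m|\coloneqq|m_1|+\dots+|m_d|.
\]
The \emph{spectrum} of a function is the support of its Fourier transform.
Let $0<p<\infty$. A set $E\subseteq\Z$ is a \emph{$\Lambda(p)$ set} if there are $0<r<p$ and $C<\infty$ such that
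\begin{equation}\label{eq:Lambda}
 \norm{f}_p\leq C\norm{f}_r
\end{equation}
for every trigonometric polynomial $f$ with spectrum in $E$.
By H\"older's inequality, \eqref{eq:Lambda} then holds for every $0<r<p$, with a constant depending on $r$, and $E$ is also $\Lambda(p')$ for $p'<p$.
The closure of these polynomials in $L^1(\T)$ is denoted by $L^1_E$.
Every closed translation-invariant subspace of $L^1(\T)$ has this form.

Rudin \cite{Rud60} introduced these sets and asked whether different exponents give different classes.
For even integers $p\geq4$ he constructed $\Lambda(p)$ sets that are not $\Lambda(q)$ for any $q>p$.
Bourgain \cite{Bou89} did so for every $p>2$, and Talagrand \cite{Tal95} gave another proof.
Below $2$ the situation is different.
Using Rosenthal's work on subspaces of $L^p$ \cite{Ros73}, Bachelis and Ebenstein \cite{BE74} showed that a $\Lambda(p)$ set with $1\leq p<2$ is $\Lambda(p+\varepsilon)$ for some $\varepsilon>0$, and that $L^1_E$ is reflexive exactly when $E$ is $\Lambda(1)$.
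Hare \cite{Har88a} extended the first statement to $0<p<2$.
These results leave open whether every $\Lambda(1)$ set is $\Lambda(2)$; see the survey \cite{Bou01}.
To our knowledge, no two of the classes $\Lambda(p)$ with $0<p\leq2$ were previously known to differ.

Our sets are assembled from blocks of the form
\begin{equation}\label{eq:block}
 \{m\in\Z^d:\ m_i\geq0\text{ for all }i,\ |m|=D\}\cap(m_0+L),
\end{equation}
where $L\subseteq\Z^d$ is a random lattice of exponentially large index and $D$ is proportional to $d$.
A function with spectrum in \eqref{eq:block} is a homogeneous analytic polynomial whose modulus is invariant under a large finite group.

Several ingredients have been used before.
In \cite[Section~1.3]{Nas26}, large values of a function satisfying local linear relations are controlled by an expansion estimate for small sets. That mechanism was our starting point, although no result of \cite{Nas26} is needed here.
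Expansion also yields well-spread subspaces in \cite{GLR10} and Tauberian operators in \cite{JNST}, and the kernels studied in \cite{GMM22} are spread in $\ell_p$ for $p<2$ but not in $\ell_2$. Those subspaces are not translation invariant.
Fourier analysis on quotients by codes and lattices is developed in \cite{KN06}, and thinning a tensor power at random is the method of \cite{AS99}.
Our estimate for powers of an analytic function rests on the computation behind the Hardy--Stein identity \cite{Ste33}; its Gaussian counterpart is Carlen's identity \cite{Car91}.
The contribution of this paper is to combine these ideas with a count of short lattice relations that is sharp enough to separate two exponents.

\begin{maintheorem}[Separation of the classes]\label{thm:main}
For every $0<q\leq2$ there is a set $E\subseteq\N$ that is a $\Lambda(5q/8)$ set and is not a $\Lambda(q)$ set.
In particular, there is a $\Lambda(5/4)$ set that is not $\Lambda(2)$, and there is a $\Lambda(1)$ set that is not $\Lambda(8/5)$.
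\end{maintheorem}

Recall that a Banach space has \emph{type} $s\in[1,2]$ if there is $T<\infty$ such that
$\E\norm{\sum_i\varepsilon_ix_i}\leq T(\sum_i\norm{x_i}^s)^{1/s}$
for all finite families $(x_i)$, where the $\varepsilon_i$ are independent fair signs.

\begin{maintheorem}[The reflexive subspace]\label{thm:reflexive}
Let $8/5<q<2$, and let $E$ be as in Theorem~\ref{thm:main}.
The translation-invariant subspace $L^1_E$ of $L^1(\T)$ is reflexive and has type $5q/8$, but it has no type $s>q$.
It is therefore not isomorphic to a Hilbert space.
\end{maintheorem}

We do not separate every pair of exponents. The ratio $5/8$ comes from a counting estimate, and our argument does not bring it close to $1$. We also do not decide whether every $\Lambda(2)$ set is $\Lambda(2+\varepsilon)$ for some $\varepsilon>0$.

The paper has two sections.
Section~\ref{sec:lattice} constructs lattices of index about $1.52^d$ whose vectors of length at most $d/6$ satisfy few additive relations.
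It follows that a function with spectrum in such a lattice cannot be concentrated on a small set if its average frequency stays below $d/6$.

Section~\ref{sec:polynomials} proves Theorems~\ref{thm:main} and~\ref{thm:reflexive}.
If $f$ has spectrum in \eqref{eq:block}, then $|f|^{p/2}$ has spectrum in $L$ and average frequency at most $pD/4$.
This gives a dimension-free $\Lambda(p)$ estimate when $pD$ stays below $2d/3$.
In the other direction, a product of one-variable kernels gives a block with $qD\leq1.06\,d$ on which the $\Lambda(q)$ constant is exponentially large.
The two conditions are compatible when $p=5q/8$.
A lacunary substitution then carries the blocks into $\Z$.

\section{Lattices with few short relations}\label{sec:lattice}
\subsection{Counting estimates}

Put
\[
 B_d\coloneqq\{m\in\Z^d:|m|\leq d/6\}.
\]

\begin{lemma}[Small balls]\label{lem:balls}
There are at most $1.43^d$ vectors $m\in\Z^d$ with $|m|\leq d/12$, and $\#B_d\leq2^d$.
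\end{lemma}
\begin{proof}
We have $\sum_{m\in\Z^d}16^{-|m|}=(17/15)^d$.
Hence at most $(17/15)^d16^{ad}$ vectors satisfy $|m|\leq ad$.
Now use $\frac{17}{15}2^{1/3}<1.43$ and $\frac{17}{15}2^{2/3}<2$.
\end{proof}

The main count concerns solutions of $u_1+u_2+u_3+u_4=0$.
For such a quadruple in $\Z^d$, define the weight
\begin{equation}\label{eq:weight}
 W(u_1,u_2,u_3,u_4)\coloneqq
 \Bigl(\frac{15}8\Bigr)^{\frac{|u_1|+|u_2|}2}\,
 15^{-\frac{|u_3|+|u_4|}2}\,
 2^{|u_1+u_2|-\frac{|u_1+u_3|+|u_1+u_4|}2}.
\end{equation}

\begin{lemma}[Total weight]\label{lem:weight}
For all $u_1,u_2\in\Z^d$,
\[
 \sum_{u_3+u_4=-u_1-u_2}W(u_1,u_2,u_3,u_4)\leq\Bigl(\frac{15}{14}\Bigr)^d.
\]
\end{lemma}
\begin{proof}
The sum is a product over the coordinates, so we may take $d=1$.
Put $N=|u_1+u_2|$, $M=|u_1-u_2|$ and $y=u_3-u_4$.
Then $M$ has the parity of $N$, and $y$ runs once through the integers of that parity.
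Three applications of the identity $|s|+|t|=\max(|s+t|,|s-t|)$ give
\[
 W=\Bigl(\frac{15}8\Bigr)^{\max(N,M)/2}\,15^{-\max(N,|y|)/2}\,2^{N-\max(M,|y|)/2}.
\]
Below we use $k+1\leq2^k$ for integers $k\geq0$, and we write $t_+=\max(t,0)$.

Suppose that $M=N+2j$ with $j\geq0$.
Each of the $N+1$ values of $y$ with $|y|\leq N$ has weight $2^{-N}(15/16)^j$.
For the two values with $|y|=N+2l$, $l\geq1$, this weight is multiplied by $15^{-l}2^{-(l-j)_+}$.
If $j=0$, the sum is
\[
 2^{-N}\Bigl(N+1+\frac2{29}\Bigr)\leq\frac{31}{29}<\frac{15}{14}.
\]
If $j\geq1$, it is at most
\[
 \frac{15}{16}\,2^{-N}\Bigl(N+1+\frac17\Bigr)\leq\frac{15}{16}\cdot\frac87=\frac{15}{14}.
\]

Suppose instead that $N=M+2j$ with $j\geq1$.
Each of the $M+1$ values with $|y|\leq M$ has weight $2^{-M-j}$.
For the two values with $|y|=M+2l$, $l\geq1$, this weight is multiplied by $2^{-l}15^{-(l-j)_+}$.
If $j=1$, the sum is $2^{-M-1}(M+1+30/29)\leq59/58$.
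If $j\geq2$, it is at most $2^{-M-2}(M+3)\leq3/4$.
\end{proof}

For $u_1,u_2\in B_d$, let $\Comp(u_1,u_2)$ consist of those $u_3\in B_d$ for which $u_4\coloneqq-u_1-u_2-u_3$ belongs to $B_d$ and
\begin{equation}\label{eq:completion}
 |u_3|+|u_4|\leq|u_1|+|u_2|+\frac d{300},\qquad
 |u_1+u_3|+|u_1+u_4|\leq2|u_1+u_2|.
\end{equation}

\begin{corollary}[Completions]\label{cor:completions}
For all $u_1,u_2\in B_d$ we have $\#\Comp(u_1,u_2)\leq1.518^d$.
\end{corollary}
\begin{proof}
Let $u_3\in\Comp(u_1,u_2)$.
By the second condition in \eqref{eq:completion}, the last factor in \eqref{eq:weight} is at least $1$.
The first condition and the bound $|u_3|+|u_4|\leq d/3$ then give
\[
 W\geq\Bigl(\frac{15}8\Bigr)^{-d/600}8^{-(|u_3|+|u_4|)/2}\geq2^{-d/600}\,2^{-d/2}.
\]
Apply Lemma~\ref{lem:weight}, and note that $\frac{15}{14}\sqrt2<1.516$ and $2^{1/600}<1.0012$.
\end{proof}

\subsection{The random lattice}

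Fix the constants $b$ and $\rho\in(0,1)$ by
\begin{equation}\label{eq:constants}
 b\coloneqq1.52,\qquad \frac1{1-\rho^2}=1.525.
\end{equation}
Let $P$ be the Poisson kernel of the point $\rho$, and let $\Pi$ be its $d$-fold product:
\[
 P(z)\coloneqq\frac{1-\rho^2}{|1-\rho z|^2}=\sum_{k\in\Z}\rho^{|k|}z^k,
 \qquad \Pi(z)\coloneqq\prod_{i=1}^dP(z_i).
\]
The function $\log|1-\rho z|$ is harmonic near the closed unit disc, so its integral against $P$ equals $\log(1-\rho^2)$. Consequently
\begin{equation}\label{eq:entropy}
 \int_\T P\log P=-\log(1-\rho^2)=\log1.525>\log b.
\end{equation}

For each $d$, choose a prime $Q$ with $b^d\leq Q\leq2b^d$, and put $\omega=e^{2\pi i/Q}$.
A vector $v\in(\Z/Q\Z)^d$ determines a lattice and a rotation of $\T^d$:
\begin{equation}\label{eq:lattice}
 L\coloneqq\{m\in\Z^d:\pair mv\equiv0\ (\mathrm{mod}\ Q)\},\qquad
 \tau z\coloneqq(\omega^{v_1}z_1,\dots,\omega^{v_d}z_d).
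\end{equation}

\begin{proposition}[Choice of the lattice]\label{prop:lattice}
There are integers $n$ and $d_0$ such that, for every $d\geq d_0$, some $v$ has the following properties:
\begin{enumerate}
\item $|m|>d/12$ for every nonzero $m\in L$;
\item $\#\bigl(L\cap\Comp(u_1,u_2)\bigr)\leq5^n$ for all $u_1,u_2\in B_d$;
\item $\displaystyle\int_{\T^d}\max_{0\leq k<Q}\Pi(\tau^kz)\,dz\geq Q/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $n$ with $4(1.518/b)^n<1$, and choose $v$ uniformly at random.
We show that the three properties hold with probability tending to $1$ as $d\to\infty$.

Let $1\leq l\leq n$, and let $l$ vectors of $B_d$ be linearly independent over $\mathbb R$.
Their matrix has a nonzero $l\times l$ minor, of absolute value at most $(d/6)^l$.
For large $d$ this is less than $Q$, so the vectors remain independent modulo $Q$.
Hence they all belong to $L$ with probability exactly $Q^{-l}$.

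Taking $l=1$ and using Lemma~\ref{lem:balls}, we see that (i) fails with probability at most $(1.43/b)^d$.

For (ii) we use the rank argument of Zyablov and Pinsker \cite{ZP81}.
By Lemma~\ref{lem:balls} and Corollary~\ref{cor:completions}, the probability that some set $L\cap\Comp(u_1,u_2)$ contains $n$ independent vectors is at most
\[
 4^d\cdot1.518^{nd}\,Q^{-n}\leq\bigl(4(1.518/b)^n\bigr)^d\longrightarrow0.
\]
Suppose that this does not happen and that (i) holds.
Then $L\cap\Comp(u_1,u_2)$ lies in a real subspace of dimension less than $n$.
In that subspace, the $\ell_1$ balls of radius $d/24$ about its points are disjoint and are contained in the ball of radius $5d/24$ about the origin.
Comparing volumes proves (ii).

For (iii), put $Y(v)=Q^{-1}\int\max_k\Pi(\tau^kz)\,dz$.
Bounding the maximum by the sum gives $Y\leq1$.
For nonnegative numbers that are not all zero, $\max_ka_k\geq\sum_ka_k^2/\sum_ka_k$.
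Since $\tau$ preserves the measure and $\tau^Q$ is the identity, it follows that
\begin{equation}\label{eq:Y}
 Y(v)\geq\int_{\T^d}\frac{\Pi(z)^2}{\Pi(z)+\sum_{k=1}^{Q-1}\Pi(\tau^kz)}\,dz.
\end{equation}
For $1\leq k<Q$, the vector $kv$ is uniformly distributed. Thus, for every $z$ and all large $d$,
\[
 \E_v\Pi(\tau^kz)=\prod_{i=1}^d\sum_{l\in Q\Z}\rho^{|l|}z_i^l
 \leq\Bigl(\frac{1+\rho^Q}{1-\rho^Q}\Bigr)^d\leq2.
\]
Jensen's inequality applied to \eqref{eq:Y} yields
\[
 \E_vY\geq\int_{\T^d}\frac{\Pi(z)}{\Pi(z)+2Q}\,\Pi(z)\,dz.
\]
Under the probability measure $\Pi(z)\,dz$, the coordinates are independent with density $P$.
By the law of large numbers and \eqref{eq:entropy}, $d^{-1}\log\Pi$ converges in probability to $\log1.525>\log b$.
Hence $\E_vY\to1$. As $Y\leq1$, we have $Y\geq1/2$ with probability tending to $1$.
\end{proof}

For each $d\geq d_0$ we fix such a vector $v$ and denote its lattice by $L_d$.

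\subsection{The fourth moment}

A bound on the number of representations gives an $L^4$ estimate, as in \cite{Rud60}.
Here we have such a bound only for one of the three ways of splitting a quadruple into pairs, and this is enough.

\begin{proposition}[Short lattice vectors]\label{prop:L4}
There is an absolute constant $K_0$ such that, for $d\geq d_0$, every real trigonometric polynomial $h$ on $\T^d$ with spectrum in $(L_d\cap B_d)\setminus\{0\}$ satisfies
\[
 \norm{h}_4\leq K_0\norm{h}_2.
\]
\end{proposition}
\begin{proof}
First suppose that the spectrum lies in one of the shells
\[
 S_l\coloneqq\Bigl\{m\in L_d:\frac{(l-1)d}{600}<|m|\leq\frac{ld}{600}\Bigr\}
 \qquad(1\leq l\leq100).
\]
Write $a_m=|\widehat h(m)|$.
Let $\mathcal Q$ be the set of quadruples in $S_l$ with sum zero for which
\[
 |u_1+u_2|\geq\max(|u_1+u_3|,|u_1+u_4|).
\]
Every quadruple in $S_l$ with sum zero either belongs to $\mathcal Q$, or does so after $u_2$ is interchanged with $u_3$ or with $u_4$.
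Expanding $\int h^4$ therefore gives
\[
 \norm{h}_4^4\leq3\sum_{\mathcal Q}a_{u_1}a_{u_2}a_{u_3}a_{u_4}
 \leq\frac32\sum_{\mathcal Q}\bigl(a_{u_1}^2a_{u_2}^2+a_{u_3}^2a_{u_4}^2\bigr).
\]
The set $\mathcal Q$ is invariant under $(u_1,u_2,u_3,u_4)\mapsto(u_3,u_4,u_1,u_2)$, because $|u_3+u_4|=|u_1+u_2|$ and $|u_3+u_2|=|u_1+u_4|$.
So the two terms on the right have the same sum.
Every quadruple in $\mathcal Q$ satisfies \eqref{eq:completion}.
By Proposition~\ref{prop:lattice}(ii), each pair $(u_1,u_2)$ thus occurs in at most $5^n$ of them, and
\[
 \norm{h}_4^4\leq3\cdot5^n\norm{h}_2^4.
\]
A general $h$ is the orthogonal sum of its $100$ shell components, which are real because the shells are symmetric.
The triangle and Cauchy--Schwarz inequalities give the result with $K_0=10(3\cdot5^n)^{1/4}$.
\end{proof}

\subsection{Functions of low average frequency}

We shall treat several blocks at once.
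Let $d_1,\dots,d_J\geq d_0$, and put
\[
 \Omega\coloneqq\prod_{j=1}^J\T^{d_j},\qquad
 \mathcal L\coloneqq\prod_{j=1}^JL_{d_j},\qquad
 \nu(m)\coloneqq\sum_{j=1}^J\frac{|m^{(j)}|}{d_j},
\]
where $m=(m^{(1)},\dots,m^{(J)})$ and $m^{(j)}\in\Z^{d_j}$.

\begin{theorem}[Spreading]\label{thm:spread}
There is an absolute constant $K$ with the following property.
If $g\in L^2(\Omega)$ is real, has spectrum in $\mathcal L$, and satisfies
\begin{equation}\label{eq:low-frequency}
 \sum_m\nu(m)|\widehat g(m)|^2\leq\frac{53}{320}\norm{g}_2^2,
\end{equation}
then $\norm{g}_2\leq K\norm{g}_{4/3}$.
\end{theorem}
\begin{proof}
Let $\Sigma=\{m\in\mathcal L:\nu(m)\leq1/6\}$, and let $h$ be the orthogonal projection of $g$ onto the functions with spectrum in $\Sigma$.
Since $\frac{53}{320}=\frac{159}{160}\cdot\frac16$, Markov's inequality and \eqref{eq:low-frequency} give
\begin{equation}\label{eq:mass}
 \norm{h}_2^2\geq\frac1{160}\norm{g}_2^2.
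\end{equation}

By Proposition~\ref{prop:lattice}(i), a vector in $\Sigma$ has at most one nonzero component $m^{(j)}$.
Hence $h=h_0+\sum_{j=1}^Jh_j$, where $h_0$ is constant and $h_j$ is a real polynomial on the $j$th factor with spectrum in $(L_{d_j}\cap B_{d_j})\setminus\{0\}$.
The functions $h_1,\dots,h_J$ are independent and have mean zero.
By Proposition~\ref{prop:L4},
\[
 \int\Bigl(\sum_{j=1}^Jh_j\Bigr)^4
 \leq\sum_{j=1}^J\norm{h_j}_4^4+3\Bigl(\sum_{j=1}^J\norm{h_j}_2^2\Bigr)^2
 \leq(K_0^4+3)\norm{h}_2^4.
\]
Thus $\norm{h}_4\leq K_1\norm{h}_2$ with $K_1=1+(K_0^4+3)^{1/4}$.
H\"older's inequality now gives
\[
 \norm{h}_2^2=\int hg\leq\norm{h}_4\norm{g}_{4/3}\leq K_1\norm{h}_2\norm{g}_{4/3}.
\]
Together with \eqref{eq:mass}, this proves the theorem with $K=13K_1$.
\end{proof}

\section{Homogeneous polynomials and \texorpdfstring{$\Lambda(p)$}{Lambda(p)} sets}\label{sec:polynomials}

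A \emph{homogeneous polynomial of degree $D$} on $\T^d$ will mean a linear combination of monomials $z^m$ with nonnegative exponents and $|m|=D$.
We identify it with its holomorphic extension to $\mathbb C^d$.

\subsection{The frequencies of a power of the modulus}

Let $\D$ be the unit disc, let $dA$ be area measure, and let $\partial_t$ denote the radial derivative.

\begin{lemma}[A Hardy--Stein estimate]\label{lem:HS}
Let $\gamma$ be smooth and strictly positive near $\overline\D$, and suppose that $\log\gamma$ is subharmonic.
Then the Fourier coefficients of $\gamma|_\T$ satisfy
\[
 \sum_{k\in\Z}|k|\,|\widehat\gamma(k)|^2\leq\frac14\int_\T\partial_t(\gamma^2).
\]
\end{lemma}
\begin{proof}
The harmonic extension of $\gamma|_\T$ has Dirichlet integral $2\pi\sum_k|k||\widehat\gamma(k)|^2$.
By the Dirichlet principle, this is at most $\int_\D|\nabla\gamma|^2\,dA$.
Moreover,
\[
 \Delta(\gamma^2)=4|\nabla\gamma|^2+2\gamma^2\Delta\log\gamma\geq4|\nabla\gamma|^2.
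\]
Green's formula gives $\int_\D\Delta(\gamma^2)\,dA=2\pi\int_\T\partial_t(\gamma^2)$, and the estimate follows.
\end{proof}

\subsection{The dimension-free \texorpdfstring{$L^p$}{Lp} estimate}

\begin{theorem}[Reverse H\"older inequality]\label{thm:upper}
Let $0<p<\infty$ and $d_1,\dots,d_J\geq d_0$.
For each $j$, let $f_j$ be a homogeneous polynomial of degree $D_j\geq1$ on the $j$th factor of $\Omega$, with spectrum in a single coset of $L_{d_j}$.
Suppose that
\begin{equation}\label{eq:degree}
 pD_j\leq\frac{53}{80}\,d_j\qquad(1\leq j\leq J).
\end{equation}
Then $f=f_1+\dots+f_J$ satisfies
\[
 \norm{f}_p\leq C_p\norm{f}_{2p/3},
\]
where $C_p$ depends only on $p$.
\end{theorem}
\begin{proof}
For $\varepsilon>0$, put
\[
 S\coloneqq\Bigl(\sum_{j=1}^J|f_j|^2\Bigr)^{1/2},\qquad
 g\coloneqq(\varepsilon+S^2)^{p/4}.
\]
Each $|f_j|^2$ has spectrum in the group $\mathcal L$.
On $\Omega$, the function $g$ is a uniform limit of polynomials in $S^2$, so it also has spectrum in $\mathcal L$.

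Fix all variables but one.
Then $\varepsilon+S^2=|\Phi|^2$ for the vector-valued holomorphic function $\Phi=(\sqrt\varepsilon,f_1,\dots,f_J)$ of the remaining variable, and
\[
 \Delta\log|\Phi|^2=4\,\frac{|\Phi|^2|\Phi'|^2-|\pair{\Phi'}{\Phi}|^2}{|\Phi|^4}\geq0.
\]
So Lemma~\ref{lem:HS} applies to $g$ in each variable.
Integrate its conclusion over the other variables, use Parseval's identity, and sum over the variables of the $j$th factor.
By homogeneity, the radial derivatives of $|f_j|^2$ in these variables add up to $2D_j|f_j|^2$. We obtain
\begin{equation}\label{eq:energy}
 \sum_m|m^{(j)}|\,|\widehat g(m)|^2
 \leq\frac14\int_\Omega\frac p2(\varepsilon+S^2)^{p/2-1}\cdot2D_j|f_j|^2
 =\frac{pD_j}4\int_\Omega g^2\,\frac{|f_j|^2}{\varepsilon+S^2}.
\end{equation}
Divide by $d_j$ and sum over $j$. In view of \eqref{eq:degree}, this gives \eqref{eq:low-frequency}.
Theorem~\ref{thm:spread} yields $\norm{g}_2\leq K\norm{g}_{4/3}$.
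Letting $\varepsilon\downarrow0$, we find that
\[
 \norm{S}_p\leq K^{2/p}\norm{S}_{2p/3}.
\]

Multiplying the variables of the $j$th factor by $e^{\pi i/D_j}$ changes the sign of $f_j$ and leaves the other summands unchanged.
Thus $f$ has the same distribution as $\sum_j\varepsilon_jf_j$ for every choice of signs.
By Khintchine's inequality, $\norm{f}_s$ and $\norm{S}_s$ are equivalent for every $0<s<\infty$, with constants depending only on $s$.
Applying this with $s=p$ and $s=2p/3$ completes the proof.
\end{proof}

\subsection{Concentrated polynomials in a coset}

We now show that some coset of $L_d$ still carries a polynomial with a very uneven distribution.

\begin{theorem}[Concentration]\label{thm:lower}
For every $0<q\leq2$ there are $0<r<q$ and $c>0$ with the following property.
For all sufficiently large $d$, there is a homogeneous polynomial $f$ on $\T^d$, of degree $D\geq1$ and with spectrum in a single coset of $L_d$, such that
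\begin{equation}\label{eq:lower}
 qD\leq1.06\,d,\qquad \norm{f}_q>e^{cd}\norm{f}_r.
\end{equation}
\end{theorem}
\begin{proof}
If $f$ satisfies the conclusion for $(q,r)$ and $k\in\N$, then $f^k$ satisfies it for $(q/k,r/k)$.
We may therefore assume that $1<q\leq2$.

\emph{The product function.}
Using the principal branch, define
\[
 \varphi(z)\coloneqq(1-\rho^2)^{1/q}(1-\rho z)^{-2/q},\qquad
 F(z)\coloneqq\prod_{i=1}^d\varphi(z_i).
\]
Then $|F|^q=\Pi$ on $\T^d$.
Consider
\[
 \psi(s)\coloneqq\log\bigl(b^{1/s-1/q}\norm{\varphi}_s\bigr)
 =\Bigl(\frac1s-\frac1q\Bigr)\log b+\frac1s\log\int_\T P^{s/q}.
\]
We have $\psi(q)=0$, and $\psi'(q)=q^{-2}(\int P\log P-\log b)>0$ by \eqref{eq:entropy}.
Fix $r\in(1,q)$ with $\psi(r)<0$.

Expand $F=\sum_{D\geq0}F_D$ into homogeneous polynomials.
The series converges uniformly on $\T^d$.
For $1\leq R<1/\rho$ we have $R^DF_D(z)=\int_\T F(Rwz)\,\overline w^{\,D}\,dw$.
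Minkowski's inequality gives
\begin{equation}\label{eq:homogeneous}
 \norm{F_D}_r\leq\norm{\varphi}_r^d,\qquad
 \norm{F_D}_q\leq R^{-D}\Bigl(\frac{1-\rho^2}{1-\rho^2R^2}\Bigr)^{d/q}.
\end{equation}
By \eqref{eq:constants}, the logarithmic derivative of the last fraction at $R=1$ is $2\rho^2/(1-\rho^2)=1.05$.
We can thus fix $R\in(1,1/\rho)$ such that
\[
 \theta\coloneqq R^{-1.06}\,\frac{1-\rho^2}{1-\rho^2R^2}<1.
\]
It follows that
\begin{equation}\label{eq:tail}
 \sum_{D>1.06d/q}\norm{F_D}_q\leq\frac R{R-1}\,\theta^{d/q}\longrightarrow0
 \qquad(d\to\infty).
\end{equation}

\emph{Decomposition into cosets.}
For a continuous function $H$ on $\T^d$ and $0\leq l<Q$, put
\[
 (U_lH)(z)\coloneqq\sum_{k=0}^{Q-1}\omega^{-lk}H(\tau^kz).
\]
The operator $U_l$ multiplies $z^m$ by $Q$ if $\pair mv\equiv l$ modulo $Q$, and annihilates it otherwise.
In particular, $U_lF_D$ is homogeneous of degree $D$ and has spectrum in a single coset of $L_d$.
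Fourier inversion and Parseval's identity on $\Z/Q\Z$ give, at every point $z$,
\begin{equation}\label{eq:cyclic}
 \max_k|H(\tau^kz)|\leq\frac1Q\sum_l|U_lH(z)|,\qquad
 \frac1Q\sum_l|U_lH(z)|^2=\sum_k|H(\tau^kz)|^2.
\end{equation}
For $1\leq s\leq2$ define the seminorm
\[
 N_s(H)\coloneqq\Bigl(\frac1Q\sum_l\norm{U_lH}_s^q\Bigr)^{1/q}.
\]
We use in turn $q\leq2$, Minkowski's mixed-norm inequality for $s\leq2$, and \eqref{eq:cyclic} together with $\norm{\cdot}_{\ell_2}\leq\norm{\cdot}_{\ell_s}$. This gives
\begin{equation}\label{eq:N-upper}
 N_s(H)\leq\Bigl(\frac1Q\sum_l\norm{U_lH}_s^2\Bigr)^{1/2}
 \leq\Bigl\lVert\Bigl(\frac1Q\sum_l|U_lH|^2\Bigr)^{1/2}\Bigr\rVert_s
 \leq Q^{1/s}\norm{H}_s.
\end{equation}
On the other hand, \eqref{eq:cyclic}, Jensen's inequality and Proposition~\ref{prop:lattice}(iii) give
\begin{equation}\label{eq:N-lower}
 N_q(F)^q\geq\int_{\T^d}\max_k\Pi(\tau^kz)\,dz\geq Q/2.
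\end{equation}

\emph{Choice of the degree and the coset.}
By \eqref{eq:tail}, \eqref{eq:N-upper} and \eqref{eq:N-lower}, for large $d$ we have
\[
 \sum_{D\leq1.06d/q}N_q(F_D)\geq\tfrac13Q^{1/q}.
\]
The sum has at most $2d$ terms, so one of these degrees satisfies $N_q(F_D)\geq Q^{1/q}/(6d)$.
For the same $D$, \eqref{eq:homogeneous} and \eqref{eq:N-upper} give
\[
 N_r(F_D)\leq Q^{1/r}\norm{\varphi}_r^d\leq2Q^{1/q}e^{\psi(r)d},
\]
where we used $Q\leq2b^d$.
With $c=-\psi(r)/2$, it follows that $N_q(F_D)>e^{cd}N_r(F_D)$ for large $d$.
Hence $\norm{U_lF_D}_q>e^{cd}\norm{U_lF_D}_r$ for some $l$, and we take $f=U_lF_D$.
The strict inequality shows that $f$ is not constant, so $D\geq1$.
\end{proof}

\subsection{Passage to the circle}

Comparing polynomials in independent variables with their lacunary substitutions is a classical device; see \cite{Mey68}.
We prove a qualitative version that also covers exponents below $1$.

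\begin{lemma}[Lacunary substitution]\label{lem:transfer}
Let $(M_k)_{k\geq1}$ be nonnegative integers and let $I\subset(0,\infty)$ be finite.
There are positive integers $(N_k)_{k\geq1}$ with $N_k>\sum_{l<k}M_lN_l$ such that the following holds.
If $f$ is an analytic polynomial in finitely many variables, of degree at most $M_k$ in $z_k$ for every $k$, and $f^\sharp(z)\coloneqq f(z^{N_1},z^{N_2},\dots)$, then
\[
 \tfrac12\norm{f}_s^s\leq\norm{f^\sharp}_s^s\leq2\norm{f}_s^s\qquad(s\in I).
\]
\end{lemma}
\begin{proof}
For $\Psi\in C(\T^2)$,
\[
 \int_\T\Psi(z,z^N)\,dz\longrightarrow\int_{\T^2}\Psi\qquad(N\to\infty).
\]
This is clear for characters and extends by density.
Since the functionals involved have norm $1$, the convergence is uniform on compact subsets of $C(\T^2)$.

Set $N_1=1$, and suppose that $N_1,\dots,N_{k-1}$ have been chosen.
Let $V_k$ be the finite-dimensional space of analytic polynomials in $(z,w)$ of degree at most $\sum_{l<k}M_lN_l$ in $z$ and at most $M_k$ in $w$.
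The functions $|H|^s$ with $H\in V_k$, $\norm{H}_\infty=1$ and $s\in I$ form a compact subset of $C(\T^2)$, and their integrals are bounded away from zero.
Hence we can choose $N_k>\sum_{l<k}M_lN_l$ so large that
\[
 e^{-2^{-k}}\int_{\T^2}|H|^s\leq\int_\T|H(z,z^{N_k})|^s\,dz\leq e^{2^{-k}}\int_{\T^2}|H|^s
 \qquad(H\in V_k,\ s\in I).
\]
Given $f$, substitute $z_k=z_1^{N_k}$ successively for $k=2,3,\dots$.
At step $k$, with the later variables fixed, the current polynomial belongs to $V_k$ as a function of $(z_1,z_k)$.
Apply the last estimate and integrate over the later variables.
The total factor lies between $e^{-1/2}$ and $e^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $p=5q/8$, and take $r$ and $c$ from Theorem~\ref{thm:lower}.
Choose sufficiently large dimensions $d_j\to\infty$.
Let $f_j^*$ be the polynomial on $\T^{d_j}$ supplied by that theorem, let $D_j$ be its degree, and let $E_j$ be its spectrum.
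Place these polynomials on disjoint sets of variables, and enumerate all the variables as $z_1,z_2,\dots$.
Regard $\widetilde E=\bigcup_jE_j$ as a set of finitely supported sequences.

By \eqref{eq:lower},
\[
 pD_j\leq\tfrac58\cdot1.06\,d_j=\tfrac{53}{80}\,d_j.
\]
Theorem~\ref{thm:upper} therefore gives $\norm{f}_p\leq C_p\norm{f}_{2p/3}$ for every polynomial $f$ with spectrum in $\widetilde E$.

Apply Lemma~\ref{lem:transfer} with $I=\{2p/3,p,r,q\}$, taking $M_k=D_j$ when $z_k$ belongs to the $j$th set of variables. Define
\[
 E\coloneqq\Bigl\{\sum_km_kN_k:m\in\widetilde E\Bigr\}\subseteq\N.
\]
Every polynomial with spectrum in $E$ equals $f^\sharp$ for some $f$ with spectrum in $\widetilde E$.
So $E$ is a $\Lambda(p)$ set.
The polynomials $(f_j^*)^\sharp$ have spectrum in $E$, and
\[
 \frac{\norm{(f_j^*)^\sharp}_q}{\norm{(f_j^*)^\sharp}_r}\geq2^{-1/q-1/r}e^{cd_j}\longrightarrow\infty.
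\]
So $E$ is not a $\Lambda(q)$ set.
The particular cases in the statement are $q=2$ and $q=8/5$.
\end{proof}

\subsection{The reflexive subspace and the size of the gap}

The passage from type to integrability uses random translates and is standard; compare \cite{Ros73,BE74}.

\begin{proof}[Proof of Theorem~\ref{thm:reflexive}]
Here $p=5q/8$ lies in $(1,2)$, and the $L^1$ and $L^p$ norms are equivalent on polynomials with spectrum in $E$.
Thus $L^1_E$ is isomorphic to a closed subspace of $L^p(\T)$. It is therefore reflexive and has type $p$.

Suppose that it has type $s\in(q,2]$ with constant $T$.
Let $f$ be a polynomial with spectrum in $E$ and $\norm{f}_1=1$.
For $w_1,\dots,w_k\in\T$, the translates $f(w_i\,\cdot)$ belong to $L^1_E$, so
\[
 \int_\T\max_{i\leq k}|f(w_iz)|\,dz
 \leq\E\Bigl\lVert\sum_{i=1}^k\varepsilon_if(w_i\,\cdot)\Bigr\rVert_1\leq Tk^{1/s}.
\]
Averaging over independent uniform points $w_i$ gives $\E\max_{i\leq k}|f(w_i)|\leq Tk^{1/s}$.
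Let $\lambda>0$, and suppose that the set $\{|f|>\lambda\}$ has measure $\alpha>0$.
Take $k=\lceil1/\alpha\rceil\leq2/\alpha$.
The maximum exceeds $\lambda$ with probability $1-(1-\alpha)^k\geq1/2$, and hence $\alpha\leq(4T/\lambda)^s$.
Since $q<s$, integrating this tail estimate bounds $\norm{f}_q$ independently of $f$.
Then $E$ would be a $\Lambda(q)$ set, a contradiction.

Hilbert spaces have type $2$, which proves the last assertion.
\end{proof}

\begin{corollary}\label{cor:classes}
The classes of $\Lambda(2^{1-j})$ sets, $j\geq0$, are pairwise distinct.
There is also a set of integers that is $\Lambda(5/8)$ and is not $\Lambda(1)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $q=2^{1-j}$, and note that $5q/8>q/2$.
\end{proof}

\begin{remark}
Hare \cite{Har88b} proved that a $\Lambda(p)$ set, for any $p>0$, cannot contain parallelepipeds of arbitrarily large dimension.
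By Corollary~\ref{cor:classes}, this arithmetic condition does not imply $\Lambda(1)$.
\end{remark}

\begin{example}
The lattice condition in Theorem~\ref{thm:upper} cannot be dropped.
For $2D\leq d$, the polynomial $f=\prod_{i=1}^D(z_{2i-1}+z_{2i})$ is homogeneous of degree $D$, and
\[
 \frac{\norm{f}_p}{\norm{f}_{2p/3}}=\Bigl(\frac{\norm{1+z}_p}{\norm{1+z}_{2p/3}}\Bigr)^D.
\]
This grows exponentially with $D$.
The spectrum of $f$ contains pairs of points at distance $2$, which Proposition~\ref{prop:lattice}(i) excludes from a coset of $L_d$ when $d$ is large.
\end{example}

\begin{remark}
Two numbers govern the construction: the radius $ad$ up to which the lattice points satisfy an $L^4$ estimate, and the index $b^d$.
The upper estimate requires $pD<4ad$, while the concentrated polynomial has $qD$ close to $2(b-1)d$.
The method therefore separates $p$ from $q$ when $p/q<2a/(b-1)$.
For $a=1/6$ and $b=1.52$ this bound slightly exceeds $5/8$, and we do not claim that these values are optimal.
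The proof uses analyticity on the circle, so it does not apply as it stands to the Walsh system.
\end{remark}

\end{document}
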